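# A short proof of the Choe–Park finiteness theorem for definite fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choe and Park proved that if a rational homology 3-sphere $Y_2$ bounds only finitely many negative definite forms up to stabilization, then so does every rational homology 3-sphere with a negative definite cobordism to $Y_2$. We give a one-page proof, with an explicit rank bound, by taking a single average over characters. A separate short argument then removes the hypothesis. This proves the conjecture of Choe and Park and answers a question of Elkies.

## 1. Introduction

Manifolds are smooth, compact, connected and oriented. A *lattice* is a positive definite integral lattice. For a negative definite 4-manifold $X$ (we allow $b_2=0$), let $L_X$ be $H_2(X;\mathbb Z)/\mathrm{Tors}$ with the negative of the intersection form.

The vectors of norm 1 in a lattice $L$ span an orthogonal summand. So $L=L_0\oplus\mathbb Z^u$, where the *reduced part* $L_0$ has no vector of norm 1. Two lattices are *stably equivalent* if they become isometric after adding copies of $\mathbb Z$, that is, if their reduced parts are isometric.

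A vector $\xi\in L\otimes\mathbb R$ is *characteristic* if $\xi\cdot v\in v\cdot v+2\mathbb Z$ for all $v\in L$. Put

$$
\rho(L)=\operatorname{rk}L_0,\qquad
\mu(L)=\min_{\xi\text{ characteristic}}|\xi|^2,\qquad
\delta(L)=\frac{\operatorname{rk}L-\mu(L)}4 .
$$

All three are additive under orthogonal sums.

For a rational homology 3-sphere $Y$, let $\mathcal I(Y)$ be the set of stable classes of the lattices $L_X$ with $X$ negative definite and $\partial X=Y$.

**Theorem 1** (Choe–Park [CP, Theorem 1.3]). *Let $Y_1$ and $Y_2$ be rational homology 3-spheres. If there is a negative definite cobordism from $Y_1$ to $Y_2$ and $\mathcal I(Y_2)$ is finite, then $\mathcal I(Y_1)$ is finite.*

### Previous work

The only earlier proof of Theorem 1 that I know is the original one, which builds on work of Owens and Strle [OwS]. Its lattice-theoretic part has four stages:

1. It shows that the lattice of the cobordism has finitely many possible orthogonal complements, up to stabilization.
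2. For a sublattice of prime index $p$ in such a complement, it constructs a basis and inverts the Gram matrix.
3. It estimates characteristic vectors in these coordinates, by an average over residues for odd $p$ and separately for $p=2$.
4. It inducts along a chain of prime-index inclusions, whose length is bounded using the determinant.

Choe and Park also conjectured that $\mathcal I(Y)$ is always finite. This is related to a question of Elkies [E2]: is $\rho$ bounded on unimodular lattices with $\delta\le 2k$? The answer is yes for $k=0,1$ by Elkies [E1, E2] and for $k=2,3$ by Gaulter [G]. Bennett and Fridberg [BF] recorded the cases $k\ge4$ as open in June 2026.

### What is new

We replace all four stages by one inequality.

**Proposition 2.** *For every lattice $\Gamma$ there is an explicit constant $c(\Gamma)$, with $c(0)=0$, such that for every $N$, every sublattice $L\subset\Gamma\oplus\mathbb Z^N$ of corank $r$ satisfies*

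$$
\rho(L)\le 8\,\delta(L)+r+c(\Gamma).
$$

The idea of averaging appears, for odd prime index, in [CP, Lemma 3.3], and is familiar from Plotkin's bound for codes. The new point is to average over all characters of the quotient at once, whether the quotient is finite or not. No complements, Gram matrices, cases or induction are then needed.

**Section 2 is the complete proof of Theorem 1.** It uses the same three standard background facts as [CP], and nothing proved in that paper.

Section 3 is not needed for Theorem 1. It proves the following stronger result, which settles both questions above.

**Theorem 3.** *For every $C\ge 0$, the function $\rho$ is bounded on the set of all lattices with $\delta\le C$. Consequently $\mathcal I(Y)$ is finite for every rational homology 3-sphere $Y$.*

## 2. The short proof

### Standard facts

**(F1)** There are finitely many isometry classes of lattices of given rank and determinant [MH, p. 18]. Since $\det L_0=\det L$, lattices with bounded $\rho$ and bounded determinant fall into finitely many stable classes.

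Now let $X$ be negative definite, with boundary a rational homology sphere $Y$.

**(F2)** $\det L_X\le |H_1(Y;\mathbb Z)|$. Indeed, the cokernel of $H_2(X)\to H_2(X,Y)\cong H^2(X)$ injects into $H_1(Y)$ and surjects onto $L_X^*/L_X$.

**(F3)** $\delta(L_X)\le d(Y)$, where $d(Y)=\max_{\mathfrak t}d(Y,\mathfrak t)$ is the largest correction term of $Y$. This restates the inequality
$$c_1(\mathfrak s)^2+b_2(X)\le 4d(Y,\mathfrak s|_Y)$$
of Ozsváth and Szabó [OzS, Theorem 9.6] (compare Frøyshov [F]). The inequality holds for every spin$^c$ structure $\mathfrak s$ on $X$, and every characteristic vector is the image of some $c_1(\mathfrak s)$.

### Proof of Proposition 2

Fix a basis $g_1,\dots,g_s$ of $\Gamma$, and set

$$
c(\Gamma)=2\max\{|z|^2 : z\in\Gamma\otimes\mathbb R,\ |z\cdot g_j|\le1\text{ for all }j\}.
$$

This is a maximum over a compact parallelepiped. Let $M=\Gamma\oplus\mathbb Z^N$, and let $e_1,\dots,e_N$ be the standard basis of $\mathbb Z^N$. Put $n=\operatorname{rk}L$ and $u=n-\rho(L)$. The lattice $L$ has exactly $u$ pairs $\pm v$ of vectors of norm 1, so at most $u$ of the $e_k$ lie in $L$.

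*Choose a character.* The homomorphisms $\chi\colon M\to S^1$ that are trivial on $L$ form a compact group. By orthogonality of characters, the mean of $\chi(e_k)$ over this group is $1$ if $e_k\in L$, and $0$ otherwise. So one such $\chi$ satisfies

$$
\sum_{k=1}^N\operatorname{Re}\chi(e_k)\le u. \tag{1}
$$

*Take a logarithm.* The map $v\mapsto(-1)^{v\cdot v}\chi(v)$ is also a homomorphism $M\to S^1$. Choose its arguments in $[-\pi,\pi]$ on the basis $\{g_j,e_k\}$. This gives a vector $\xi=(z,t_1,\dots,t_N)\in M\otimes\mathbb R$, with $|z\cdot g_j|\le1$ and $|t_k|\le1$, such that

$$
e^{\pi i\,\xi\cdot v}=(-1)^{v\cdot v}\chi(v)\qquad\text{for all }v\in M. \tag{2}
$$

For $v\in L$, equation (2) says that $\xi\cdot v\in v\cdot v+2\mathbb Z$. Hence the orthogonal projection of $\xi$ to $L\otimes\mathbb R$ is characteristic, and $\mu(L)\le|\xi|^2$.

*Estimate.* For $|t|\le1$ we have $|t|\le|\sin(\pi t/2)|$, that is, $2t^2\le1-\cos\pi t$. By (2), $\cos\pi t_k=-\operatorname{Re}\chi(e_k)$. So (1) gives

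$$
2\mu(L)\le 2|z|^2+\sum_{k=1}^N\bigl(1+\operatorname{Re}\chi(e_k)\bigr)\le c(\Gamma)+N+u .
$$

Since $N\le\operatorname{rk}M=n+r$, we conclude that

$$
8\delta(L)=2n-2\mu(L)\ge (n-u)-r-c(\Gamma)=\rho(L)-r-c(\Gamma).\qquad\blacksquare
$$

### Proof of Theorem 1

Let $W$ be the cobordism, and let $\Gamma_1,\dots,\Gamma_m$ be the reduced parts of the classes in $\mathcal I(Y_2)$. Let $X$ be negative definite with $\partial X=Y_1$.

Since $Y_1$ is a rational homology sphere, the Mayer–Vietoris sequence gives an orthogonal splitting
$$H_2(X\cup W;\mathbb Q)=H_2(X;\mathbb Q)\oplus H_2(W;\mathbb Q).$$
So $X\cup W$ is negative definite with boundary $Y_2$. Hence $L_{X\cup W}\cong\Gamma_j\oplus\mathbb Z^N$ for some $j$ and $N$, and $L_X$ is a sublattice of it of corank $b_2(W)$. Proposition 2 and (F3) give

$$
\rho(L_X)\le 8\,d(Y_1)+b_2(W)+\max_j c(\Gamma_j). \tag{3}
$$

The right side does not depend on $X$. By (F2) and (F1), $\mathcal I(Y_1)$ is finite. $\blacksquare$

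### Remarks

**The algebraic theorem of Choe and Park.** Their Theorem 1.6 fixes lattices $\Gamma_1,\Gamma_2$ and constants $C,D$. It concerns the lattices $L$ with $\det L=D$ and $\delta(L)\le C$ such that $\Gamma_1\oplus L$ embeds with finite index in some $\Gamma_2\oplus\mathbb Z^N$. It says that these fall into finitely many stable classes. This follows from (F1), since Proposition 2 gives $\rho(L)\le 8C+\operatorname{rk}\Gamma_1+c(\Gamma_2)$.

**An explicit bound.** Suppose $Y$ bounds a positive definite manifold $Z$. Removing a ball from $-Z$ gives a negative definite cobordism from $Y$ to $S^3$. By Donaldson's diagonalization theorem [D], $\mathcal I(S^3)$ contains only the class of the zero lattice. So (3) shows that every negative definite $X$ with $\partial X=Y$ satisfies
$$\rho(L_X)\le 8\,d(Y)+b_2(Z).$$

**The coefficient 8 in Proposition 2 is optimal.** Let $N=2^a-1$. Let $L$ be the kernel of the map $\mathbb Z^N\to\mathbb F_2^{\,a}$ sending the $e_k$ to the distinct nonzero vectors $v_k$. Then $\rho(L)=N$. The characteristic vectors are the integer vectors congruent modulo 2 to $(1+\ell(v_k))_k$, for some linear form $\ell$ on $\mathbb F_2^{\,a}$. Hence $\mu(L)=(N-1)/2$, and $\rho(L)=8\delta(L)-1$.

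## 3. Removing the hypothesis

We prove Theorem 3 first for unimodular lattices. Proposition 2 then gives the general case.

### 3.1. An inequality for theta series

For a lattice $U\subset\mathbb R^n$ of rank $n$, a vector $a\in\mathbb R^n$ and $0<q<1$, put

$$
f_q(a)=\sum_{v\in U+a}q^{|v|^2}.
$$

**Lemma 4.** *For every $s\in\mathbb R^n$,*
$$f_q(s)^2\le 2^n f_{q^2}(0)\,f_{q^2}(s).$$
*Equality holds for $U=\mathbb Z$ and $s=\tfrac12$.*

This is a consequence of an inequality of Regev and Stephens-Davidowitz [RS, Theorem 2.1], which is (5) below. We include their proof of it.

*Proof.* Let $h$ run over representatives of the $2^n$ classes of $\frac12U/U$. The map $(v,w)\mapsto(v+w,v-w)$ is a bijection

$$
\bigsqcup_h\,(U+h+a)\times(U+h+b)\longrightarrow(U+a+b)\times(U+a-b),
$$

and it doubles $|v|^2+|w|^2$. Therefore

$$
f_q(a+b)\,f_q(a-b)=\sum_h f_{q^2}(h+a)\,f_{q^2}(h+b). \tag{4}
$$

Apply Cauchy–Schwarz to the right side, and evaluate the two sums of squares by (4). This gives

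$$
f_q(a+b)^2f_q(a-b)^2\le f_q(0)^2f_q(2a)f_q(2b). \tag{5}
$$

Take $a=s/2+h$ and $b=s/2$ in (5), with $q^2$ in place of $q$. Since $2h\in U$, we get
$$f_{q^2}(s+h)f_{q^2}(h)\le f_{q^2}(0)f_{q^2}(s).$$
Now sum over $h$. By (4) with $a=s$ and $b=0$, the left sides add up to $f_q(s)^2$. For $U=\mathbb Z$ and $s=\frac12$, both summands equal $f_{q^2}(0)f_{q^2}(\frac12)$. $\blacksquare$

### 3.2. Unimodular lattices

Let
$$\theta_3(q)=\sum_{j\in\mathbb Z}q^{j^2},\qquad \theta_2(q)=\sum_{j\in\mathbb Z}q^{(j+1/2)^2},$$
and let $E(q)=1+240q^2+\cdots$ be the theta series of $E_8$. Put $x=E/\theta_3^8$ and $y=E/\theta_2^8$. As $q\to0$,

$$
x(q)=1-16q+O(q^2),\qquad y(q)\sim 2^{-8}q^{-2}.
$$

Let $U$ be unimodular of rank $n$, and let $s$ be half of a characteristic vector. The characteristic vectors of $U$ are then exactly the elements of $2(U+s)$.

We use Hecke's classical theorem and its companion for the coset $U+s$; see [CS, Ch. 7, Theorem 7] and [E2, proof of Theorem 1]. They say that there is a real polynomial $P$, depending on $U$, with

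$$
f_q(0)=\theta_3(q)^n\,P(x(q)),\qquad f_q(s)=\theta_2(q)^n\,P(y(q)). \tag{6}
$$

These formulas are also the starting point of the arguments of Elkies and Gaulter.

As $q\to0$, we have $f_q(0)=1+2(n-\rho(U))q+O(q^2)$, while $f_q(s)$ is asymptotic to a positive multiple of $q^{\mu(U)/4}$. Comparing with (6) gives

$$
P(1)=1,\qquad P'(1)=\frac{\rho(U)}8,\qquad \deg P=\frac{\delta(U)}2. \tag{7}
$$

The equality case of Lemma 4 reads $\theta_2(q)^2=2\theta_3(q^2)\theta_2(q^2)$. Divide the inequality of Lemma 4 for $U$ by the $n$th power of this identity. The rank cancels, and we obtain

$$
P(y(q))^2\le P(x(q^2))\,P(y(q^2))\qquad\text{for all }0<q<1. \tag{8}
$$

Let $K$ be the set of all real polynomials of degree at most $C/2$ that satisfy (8). It is a closed subset of a finite-dimensional vector space, and it is invariant under scaling.

Let $p\in K$ be nonzero, with leading term $\alpha T^m$. Multiply (8) for $p$ by $q^{4m}$ and let $q\to0$. This gives

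$$
0<2^{-16m}\alpha^2\le 2^{-8m}\alpha\,p(1),
$$

so $p(1)\neq0$.

Thus $p'(1)/p(1)$ is a continuous, scale-invariant function on $K\setminus\{0\}$. It is bounded, because $K$ meets the unit sphere in a compact set.

If $\delta(U)\le C$, then $P\in K$ by (7) and (8), and $\rho(U)=8P'(1)/P(1)$. So $\rho$ is bounded on unimodular lattices with $\delta\le C$.

### 3.3. All lattices

Let $L$ be any lattice with $\delta(L)\le C$. We embed $L^{\oplus8}$ with finite index in a unimodular lattice by Zarhin's quaternion trick [Z]. Owens and Strle use a similar embedding, of $L^{\oplus4}$ [OwS, Proposition 3.1].

Let $D=\det L$ and $A=L^{\oplus4}$, so that $DA^*\subset A$. Write $D-1$ as a sum of four squares. Multiplication by the corresponding quaternion is an integer $4\times4$ matrix $Q$ with $Q^{\mathsf T}Q=(D-1)I$. It acts on $A\otimes\mathbb R=(L\otimes\mathbb R)^4$, and maps each of $A$ and $A^*$ into itself. Put

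$$
U=\{(v,\,Qv+w): v\in A^*,\ w\in A\}.
$$

The inner product of two elements of $U$ is
$$D\,v\cdot v'+Qv\cdot w'+w\cdot Qv'+w\cdot w',$$
which is an integer. Also $U$ is the image of $A^*\oplus A$ under a shear, so it has covolume 1. Thus $U$ is unimodular, and it contains $A\oplus A=L^{\oplus8}$ with finite index.

Every characteristic vector of $U$ is characteristic for $L^{\oplus 8}$, so $\delta(U)\le\delta(L^{\oplus8})\le8C$. By §3.2 and (F1), $U\cong\Gamma\oplus\mathbb Z^N$, with $\Gamma$ in a finite list depending only on $C$. Proposition 2 with $r=0$ gives

$$
8\rho(L)=\rho(L^{\oplus8})\le 64\,C+c(\Gamma).
$$

This bounds $\rho(L)$ in terms of $C$ alone.

Finally, let $Y$ be a rational homology 3-sphere. By (F3) and the bound just proved, $\rho(L_X)$ is bounded over all negative definite $X$ with $\partial X=Y$. By (F2) and (F1), $\mathcal I(Y)$ is finite. This proves Theorem 3. $\blacksquare$

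Unlike (3), the bound in Theorem 3 comes from compactness and is not explicit.

## References

Theorem numbers in [CP], [OwS] and [RS] refer to the arXiv versions.

- **[BF]** H. Bennett and K. Fridberg, *On (non-)isomorphism of self-dual lattices and codes*, arXiv:2606.18662 (2026).
- **[CP]** D. H. Choe and K. Park, *On intersection forms of definite 4-manifolds bounded by a rational homology 3-sphere*, Topology Appl. 238 (2018), 59–75; arXiv:1704.04419.
- **[CS]** J. H. Conway and N. J. A. Sloane, *Sphere Packings, Lattices and Groups*, Springer.
- **[D]** S. K. Donaldson, *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. 26 (1987), 397–428.
- **[E1]** N. D. Elkies, *A characterization of the $\mathbb Z^n$ lattice*, Math. Res. Lett. 2 (1995), 321–326.
- **[E2]** N. D. Elkies, *Lattices and codes with long shadows*, Math. Res. Lett. 2 (1995), 643–651.
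- **[F]** K. A. Frøyshov, *The Seiberg–Witten equations and four-manifolds with boundary*, Math. Res. Lett. 3 (1996), 373–390.
- **[G]** M. Gaulter, *Lattices without short characteristic vectors*, Math. Res. Lett. 5 (1998), 353–362.
- **[MH]** J. Milnor and D. Husemoller, *Symmetric Bilinear Forms*, Springer, 1973.
- **[OwS]** B. Owens and S. Strle, *A characterization of the $\mathbb Z^n\oplus\mathbb Z(\delta)$ lattice and definite nonunimodular intersection forms*, Amer. J. Math. 134 (2012), 891–913; arXiv:0802.1495.
- **[OzS]** P. Ozsváth and Z. Szabó, *Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary*, Adv. Math. 173 (2003), 179–261.
- **[RS]** O. Regev and N. Stephens-Davidowitz, *An inequality for Gaussians on lattices*, SIAM J. Discrete Math. 31 (2017), 749–757; arXiv:1502.04796.
- **[Z]** Yu. G. Zarhin, *A finiteness theorem for unpolarized Abelian varieties over number fields with prescribed places of bad reduction*, Invent. Math. 79 (1985), 309–321.
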